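\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\n}{\mathsf n}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Long-time asymptotics for the random Toda lattice]{Long-time asymptotics for the infinite Toda lattice with random initial data: convergence to a generalized Gibbs ensemble}
\author{Claude}
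\date{Autonomous unpublished manuscript}

\begin{abstract}
The infinite Toda lattice is studied for independent, identically distributed, bounded initial spacings and velocities, the velocities having a Lipschitz density. It is proved that the law of the solution converges as $t\to\infty$, with no time averaging and no smallness assumption. The limit is the generalized Gibbs ensemble whose occupation function is the density of states of the initial Lax matrix divided by twice its Lyapunov exponent. This establishes the generalized thermalization hypothesis for these nonequilibrium states. The proof builds on the way Biondini, Li and Mantzavinos located a soliton inside a modulated wave: growing poles are turned into decaying ones, and a pole matters only where a dressed phase vanishes. Here the number of poles is proportional to $t$, and the poles dress one another. The poles near the zero set of the phase are shown to converge to a Poisson process tilted by the reciprocal of a tau function, which gives an explicit formula for the limit.
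\end{abstract}

\maketitle

\section{Introduction}

This paper determines the long-time behavior of the infinite Toda lattice
\begin{equation}\label{toda}
\ddot q_n=e^{q_{n-1}-q_n}-e^{q_n-q_{n+1}},\qquad n\in\Z,\ t>0,
\end{equation}
started from a spatially homogeneous random state. In the variables $a_n=e^{(q_n-q_{n+1})/2}$ and $b_n=\dot q_n$, the equations read
\begin{equation}\label{flaschka}
\dot a_n=\tfrac12a_n(b_n-b_{n+1}),\qquad \dot b_n=a_{n-1}^2-a_n^2 .
\end{equation}
The following assumption is in force throughout.
\begin{enumerate}
\item[(A)] The variables $a_n(0)$, $b_n(0)$, $n\in\Z$, are mutually independent. The $a_n(0)$ have a common law supported in a compact subset of $(0,\infty)$. The $b_n(0)$ have a common density $f$, which is Lipschitz on $\R$ and compactly supported.
\end{enumerate}
The simplest example is a row of equally spaced particles with independent random velocities.

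The lattice is completely integrable. Its Lax matrix $J$ is the symmetric tridiagonal matrix with $J_{nn}=b_n$ and $J_{n,n+1}=a_n$, and we identify a state with its Lax matrix. Bounded data generate a unique global bounded solution, and $J(t)$ is unitarily equivalent to $J(0)$ \cite[Ch.~12]{Te}. Since $cJ(ct)$ is again a solution for every $c>0$, we may choose units so that $|b_n(0)|+a_{n-1}(0)+a_n(0)\le\frac1{20}$ almost surely. Then
\begin{equation}\label{norm}
\|J(t)\|\le\tfrac1{20},\qquad q_{n+1}(t)-q_n(t)>5\qquad\text{for all } n,\ t.
\end{equation}

The velocities stay bounded, so the system cannot approach thermal equilibrium. An infinite integrable system is expected instead to relax to a \textit{generalized Gibbs ensemble} (GGE), which remembers the densities of all the conserved quantities and nothing else \cite{R}. For the Toda lattice, a GGE is formally proportional to
\[
\exp\Big(-\tr V(J)-P\sum_n(q_{n+1}-q_n)\Big)\prod_n dq_n\,db_n .
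\]
This expectation is the \textit{generalized thermalization hypothesis}. It underlies the hydrodynamic theory of the lattice \cite{Do,S1,S2}. Its counterpart for nonlinear waves is observed in simulations and experiments \cite{AZ,Ch}, and is taken as an assumption in the theory of integrable turbulence \cite{Co}.

Convergence to a stationary state has been proved for free particles \cite{Ka}, for harmonic lattices \cite{BPT}, and for hard rods \cite{DS}, whose scattering shift is constant. For the Toda lattice, the ensembles themselves have been analyzed through their relation to beta ensembles \cite{S1,GM}. Long-time asymptotics are known for decaying data (see \cite{KT}), and soliton condensates with random scattering data were studied recently in \cite{MP}. The closest dynamical results are those of Aggarwal \cite{A1,A2}, who identified quasiparticles with localized eigenvectors of $J$ and proved their scattering relation and effective velocity. Those results concern thermal equilibrium, where the law of $J(t)$ is known at all times. To the best of our knowledge, convergence of the law was not known for any state satisfying (A), even after averaging in time.

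Our starting point is the work of Biondini, Li and Mantzavinos \cite{BLM} on the focusing nonlinear Schr\"odinger equation with a nonzero background and one pair of poles. Two features of their analysis are relevant.
\begin{enumerate}
\item[(i)] A pole with a growing residue is converted into one with a decaying residue by a rational transformation, a device that goes back to \cite{DKKZ}. After that the pole acts only through shifts.
\item[(ii)] A pole contributes at leading order only on the rays where the imaginary part of a phase vanishes at that pole. The relevant phase is the one \textit{dressed} by the background.
\end{enumerate}

We apply this scheme to a number of poles proportional to $t$, the background of each pole being formed by all the others. A maximum principle decides which poles must be reversed. The dressed phase turns out to have a simple zero, with slope of order $t$. A change of order $1/t$ in one initial velocity therefore displaces one relevant pole by an amount of order one, and hardly affects the others. This converts the continuity of the initial law into the Gibbs property of the limit.

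\section{Overview of Results}

\noindent\textbf{Definitions and notation.}
\begin{itemize}
\item $\ell=-2\,\E\log a_0(0)$ is the mean spacing. The density of states $\rho$ is the density of the averaged spectral measure of $J(0)$ at a site. Thus $\ell$ and the moments of $\rho$ are the densities of the conserved quantities.

\item With $Tg(z)=2\int\log|z-\mu|\,g(\mu)\,d\mu$, we set
\begin{equation}\label{TBA}
\Gamma=\ell+T\rho,\qquad \n=\rho/\Gamma,\qquad P=\int\n\,d\la,\qquad V=-\log\n+T\n .
\end{equation}
By the Thouless formula, $\Gamma$ is twice the Lyapunov exponent. The appendix shows that $\Gamma>0$ on $\R$ and that $\rho$ is H\"older continuous with exponent $\frac14$. The function $\n$ is the \textit{occupation function}, and the last relation in \eqref{TBA} is the thermodynamic Bethe ansatz equation of \cite{Do,S1}.

\item A \textit{pole} is a triple $p=(\la,s,\sigma)\in[-\frac1{20},\frac1{20}]\times\R\times\{\pm1\}$. A \textit{configuration} $\om$ is a locally finite collection of poles. Configurations carry the vague topology. For finite $A$, let
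\[
W(A)=\prod_{p\in A}e^{s}\prod_{\{p,p'\}\subset A}|\la-\la'|^{2\sigma\sigma'},\qquad W(\emptyset)=1 .
\]
For $k\in\Z$ and $u\in\R$, summing over finite subsets, we define
\begin{equation}\label{Ddef}
D(\om)=\sum_{A\subset\om}W(A),\qquad
D_k(\om,u)=\sum_{A\subset\om,\ \sum_A\sigma=k}W(A)\,e^{-u\sum_A\sigma\la}.
\end{equation}

\item $Q_k(\om,u)=\log\big(D_{k-1}(\om,u)/D_k(\om,u)\big)$. The state $J(\om)$ is the one with positions $Q_k(\om,0)$ and velocities $\partial_uQ_k(\om,0)$.

\item $\mathfrak m$ is the measure $\n(\la)\,d\la\,ds$ times counting measure in $\sigma$, and $\Pi_M$ is the law of the Poisson process with intensity $\mathbf 1_{s\le M}\,\mathfrak m$. The measures $e^{2PM}\Pi_M$ increase with $M$ to a $\sigma$-finite measure $\cL$. It is the product of two of the infinite-dimensional Lebesgue measures of \cite{TVY}.

\item $\vartheta$ is the lattice shift. We fix a Lipschitz probability density $\varphi$ supported in $[1,2]$.
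\end{itemize}

\medskip
\noindent\textbf{Long-time asymptotic results.} Convergence of laws means weak convergence of the joint law of any finite set of the $a_n$ and $b_n$.

\begin{theorem}[Relaxation]\label{main}
Assume \textup{(A)}. Then $Z=\int D^{-1}d\cL$ is finite and positive. As $t\to\infty$, the law of $J(t)$ converges to the probability measure $\nu$ given by
\begin{equation}\label{nu}
\int F\,d\nu=\frac{\ell}{Z}\int\sum_{k\in\Z}\varphi\big(Q_k(\om,0)\big)\,F\big(\vartheta^kJ(\om)\big)\,\frac{\cL(d\om)}{D(\om)} .
\end{equation}
In particular, the limit depends on the initial law only through $\rho$ and $\ell$.
\end{theorem}

To identify $\nu$ we use Spohn's construction of the GGE with a slowly varying pressure \cite{S1}. On $M\times M$ Jacobi matrices, consider the probability measure
\begin{equation}\label{gibbs}
\mathbb G_M\ \propto\ e^{-\tr V(J)}\prod_{k=1}^{M-1}a_k^{2P(1-k/M)}\,\frac{da_k}{a_k}\ \prod_{k=1}^Mdb_k .
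\end{equation}

\begin{theorem}[The limit is the GGE]\label{gge}
Let $V$ and $P$ be given by \eqref{TBA}. As $M\to\infty$, the measures $\mathbb G_M$ converge to a law $\mathbb G$ on half-line states, the half-line GGE with potential $V$ and pressure $P$. Its bulk is $\nu$:
\[
\frac1N\sum_{N<k\le2N}\vartheta^k\mathbb G\longrightarrow\nu,\qquad N\to\infty .
\]
\end{theorem}

\begin{remark}[Order of limits]
In Theorem \ref{main} the lattice is infinite from the outset. The theorem does not follow from equidistribution on the invariant tori of a periodic chain, for which $t\to\infty$ is taken before the volume grows.
\end{remark}

\begin{remark}[Single realizations]
For each $t$ the law of $J(t)$ is ergodic under $\vartheta$, being a factor of a product measure. Hence Theorem \ref{main} also describes the spatial averages of a typical individual solution.
\end{remark}

\noindent\textbf{Structure of the paper.} Section \ref{s-rep} expresses the solution through a configuration of poles and outlines the analysis. The dressed phase is studied in Section \ref{s-phase}. Theorems \ref{main} and \ref{gge} are proved in Sections \ref{s-main} and \ref{s-gge}. Section \ref{s-concl} contains concluding remarks, and the appendix proves the required facts about the initial Lax matrix.

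\section{The Spectral Representation and Outline of the Asymptotic Analysis}\label{s-rep}

Let $N=\lceil A_0t\rceil$, where the constant $A_0\ge20$ is fixed in Section \ref{ss-v}. Setting $a_0=a_N=0$ produces an open chain on $[1,N]$. Let $e_d(t)$ be the largest difference between the coefficients of the open and infinite chains at sites of $[1,N]$ at distance at least $d$ from the ends. By \eqref{flaschka} and \eqref{norm}, $e_{d+1}(t)\le\int_0^te_d$, so $e_d(t)\le t^d/d!$. The two solutions are therefore exponentially close on $[N/5,4N/5]$, and it suffices to study the open chain.

From now on $J$ is the initial Lax matrix of the open chain, $J_\Lambda$ is its restriction to a set of sites $\Lambda$, and $q_1(0)=0$. Let $\la_j$ and $\psi_j$ be the eigenvalues and normalized eigenvectors of $J$, and let $w_j=\psi_j(1)^2$. Moser's solution \cite{Mo} is
\begin{equation}\label{moser}
e^{-q_n(t)}=\frac{\tau_n(t)}{\tau_{n-1}(t)},\qquad
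\tau_n(t)=\sum_{|S|=n}\ \prod_{j\in S}w_je^{-t\la_j}\prod_{\{i,j\}\subset S}(\la_i-\la_j)^2 .
\end{equation}

\medskip
\noindent\textbf{Reversing poles.} Fix an observation point $\zeta\in[\ell N/3,2\ell N/3]$. All estimates below are uniform in $\zeta$. Given $J$, draw a random subset $S$ of the eigenvalue labels, of any size, with probability proportional to $e^{\zeta|S|}$ times its term in \eqref{moser}. Put
\begin{equation}\label{yj}
y_j=\zeta-t\la_j+\log w_j+2\sum_{i\in S\setminus\{j\}}\log|\la_j-\la_i| .
\end{equation}
Let $\sigma_j=-1$ for $j\in S$ and $\sigma_j=1$ otherwise. We set
\[
s_j=\sigma_jy_j,\qquad p_j=(\la_j,s_j,\sigma_j),\qquad \om=\{p_j\},\qquad \om_j=\om\setminus\{p_j\}.
\]
In Riemann--Hilbert language, $S$ is the set of reversed poles and the $e^{s_j}$ are the residues after reversal. This is the particle--hole transformation of discrete orthogonal polynomials \cite{BKMM,BO}.

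Replacing $S$ by the symmetric difference $S\triangle A$ multiplies its weight by $W(A)$. Consequently,
\begin{equation}\label{recon}
\Prob(S\mid J)=\frac1{D(\om)},\qquad q_{|S|+k}(t+u)=\zeta+Q_k(\om,u).
\end{equation}
Taking $A=\{j\}$ changes the sign of $s_j$, which gives
\begin{equation}\label{flip}
\E\sum_jg(s_j)=\E\sum_je^{s_j}g(-s_j),\qquad g\ge0 .
\end{equation}
We call $S$ \textit{stable} if $s_j\le20\log N$ for all $j$. By \eqref{flip}, this fails with probability at most $N^{-19}$.

The series \eqref{Ddef} are controlled by the quantities
\[
\Upsilon(p,\om)=\sum_{p'\in\om}\frac{e^{(s+s')/8}}{|\la-\la'|^{1/2}},\qquad
\Xi(\om)=\sum_{p\in\om}\Big(e^{s/8}+\Upsilon(p,\om\setminus p)\Big).
\]

\begin{lemma}\label{l-det}
\textup{(a)} If $|A|\le2N$, $N$ is large, and the $\la$'s in $A$ are $N^{-20}$ apart, then $W(A)\le\prod_AN^{42}e^s$.

\textup{(b)} For each $B$, the set $\{\Xi\le B\}$ is compact. The functions $D$, $D_k(\cdot,0)$ and $\partial_uD_k(\cdot,0)$ are finite and continuous on it.
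\end{lemma}

\begin{proof}
Split $A=A_+\cup A_-$ according to $\sigma$. By symmetry we may assume $d=|A_+|-|A_-|\ge0$. The product over pairs in $W(A)$ is the square of a Cauchy--Vandermonde determinant. Its row indexed by $p\in A_+$ consists of the entries $(\la-\la')^{-1}$, $p'\in A_-$, and $1,\la,\dots,\la^{d-1}$. Hadamard's inequality gives (a).

For (b), multiply each row and each Cauchy column by the corresponding $e^{s/4}$. Every row then has squared norm at most $2B^4$. Thus, for $B\ge1$, we have $W(A)\le\prod_A2B^4e^{s/2}$. In each of the three series, the terms containing a pole with $s<-M$ therefore sum to at most $C_Be^{-3M/8}$. The poles with $s\ge-M$ are bounded in number, bounded above in $s$, and uniformly separated in $\la$. Since $\Xi$ is lower semicontinuous, (b) follows.
\end{proof}

\noindent\textbf{Overview of the long-time asymptotic analysis.} By \eqref{recon}, we must find the limit law of $\om$. We use the scales
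\[
L=\lceil\log^2N\rceil,\qquad K=N^{1/1000},\qquad \eta=N^{-1/100}.
\]
The symbol $O_*(x)$ denotes a quantity bounded by $(\log N)^Cx$. A quantity is \textit{negligible} if it is $O(N^{-k})$ for every $k$. A pole is \textit{active} if $|y_j|\le10K$; the other poles have negligible residues when $S$ is stable.

The analysis has three stages. First, the dressed phase determines each $y_j$ up to $O_*(N^{3/4})$. Second, on the scale $K$ the points $(\la_j,y_j)$ are shown to have the deterministic density $\n(\la)\,d\la\,dy$. Third, changing one initial velocity moves one active pole by any prescribed amount up to $2K$, with error $o(1)$. The last two facts yield an exact identity for the limit law, and this identity has only one solution.

\section{The Dressed Phase}\label{s-phase}

\subsection{The effective velocity}\label{ss-v}
The following equation is the effective velocity equation of \cite{Do,S2}, in lattice units.

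\begin{lemma}\label{l-v}
The equation $\Gamma(\la)v(\la)=\la+T(\rho v)(\la)$ has a solution $v$ on $\R$ whose derivative is positive and locally H\"older continuous with exponent $\frac12$.
\end{lemma}

\begin{proof}
The kernel $-\log|\la-\mu|$ is positive semidefinite on $[-\frac1{20},\frac1{20}]$, and $\Gamma$ is bounded below there by a positive constant. Hence the equation has a solution in $L^2(\rho\,d\la)$. The equation extends $v$ to $\R$. By the Cauchy--Schwarz inequality, $\Gamma$ and $v$ are locally $\frac12$-H\"older.

For $c\in\R$, put $g=\rho(v-c)$ and $H(z)=\operatorname{Re}z-\ell c+Tg(z)$. This function is continuous on $\mathbb C$, symmetric under conjugation, and equal to $\Gamma(v-c)$ on $\R$. Its Laplacian is the measure $4\pi\n H\,d\la$ on $\R$. So $H$ is subharmonic where it is positive and superharmonic where it is negative, and all components of $\{H>0\}$ and $\{H<0\}$ are unbounded. On a large upper semicircle, $H$ changes sign once and is positive on the right. If $\la_1<\la_2$ and $H(\la_1)>0>H(\la_2)$, there would be disjoint paths in the closed half-disk joining $\la_1$ to the right arc and $\la_2$ to the left arc. This is impossible, so $v$ is nondecreasing.

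Now fix $\la_0$, take $c=v(\la_0)$, and translate the spectral variable so that $\la_0=0$. If $|g(\mu)|\le C|\mu|^{k-1/2}$ for an integer $k\ge1$, then
\begin{equation}\label{taylor}
H(\la)=\la-2\sum_{i=1}^k\frac{\la^i}{i}\int\frac{g(\mu)}{\mu^i}\,d\mu+O(|\la|^{k+1/2}).
\end{equation}
Indeed, the remainder $\log|1-\la/\mu|+\sum_{i\le k}(\la/\mu)^i/i$ is integrable against $|\mu|^{k-1/2}d\mu$, and the error bound follows by scaling. The case $k=1$ applies, locally uniformly in $\la_0$. It shows that $v'$ exists, is locally $\frac12$-H\"older, and satisfies $\Gamma(0)v'(0)=1-2\int g/\mu$.

Suppose that $v'(0)=0$. Then \eqref{taylor} holds with $k=2$. Since $\la H(\la)\ge0$, the quadratic term vanishes. So \eqref{taylor} holds with $k=3$, and $H(\la)=-\frac23\la^3\int g/\mu^3+O(|\la|^{7/2})$. But $g/\mu^3\ge0$, so $\la H\ge0$ forces $g=0$. Then $\Gamma(0)v'(0)=1$, a contradiction.
\end{proof}

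Fix $A_0\ge\max(20,12\max_{[-1,1]}|v|)$. For $|\la|\le1$ define
\[
X(\la)=\zeta/\ell-t\,v(\la)\in[N/4,3N/4].
\]
This is the starting site of a quasiparticle with eigenvalue $\la$ that reaches $\zeta$ at time $t$. We have $-X'\asymp N$ and
\begin{equation}\label{Xeq}
\Gamma X=\zeta-t\la+T(\rho X).
\end{equation}
Let $\cM=\Z\cap X([-\frac12,\frac12])$. For $m\in\cM$, put $\la_m^*=X^{-1}(m)$ and $\kappa_m=t\,(\Gamma v')(\la_m^*)\asymp N$.

\subsection{Regular initial data}
Let $\Lambda$ be an interval containing $m$, and let $u$ be the $m$th column of $J_\Lambda$ without its diagonal entry. Define
\[
B_m(\la)=\la-\big\langle u,(\la-J_{\Lambda\setminus m})^{-1}u\big\rangle .
\]
The matrix $J_\Lambda$ has an eigenpair $(\la,\psi)$ with $\psi(m)\ne0$ exactly when $b_m=B_m(\la)$, and then $\psi(m)^{-2}=B_m'(\la)$. A change of variables gives the spectral averaging formula
\begin{equation}\label{avg}
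\int\sum_{(\la,\psi)}\psi(m)^2\,G(b_m,\la)\,f(b_m)\,db_m=\int G(B_m(\la),\la)\,f(B_m(\la))\,d\la .
\end{equation}
Let $Y$ be the number of eigenvalues of $J_\Lambda$ in an interval $I$. Summing \eqref{avg} over $m$, and using interlacing for the second bound as in \cite{CGK}, we obtain the Wegner and Minami estimates
\begin{equation}\label{wegner}
\E Y\le C|\Lambda||I|,\qquad \E Y(Y-1)\le C|\Lambda|^2|I|^2 .
\end{equation}

The \textit{center} of an eigenvector is the first site at which its modulus is maximal. The center of $\psi_j$ is denoted by $x_j$. We call $J$ \textit{regular} if the following hold for all intervals $\Lambda\subset[1,N]$ and $I\subset\R$.
\begin{enumerate}
\item[(R1)] Each normalized eigenvector of $J_\Lambda$ is negligible at distances greater than $L$ from its center.
\item[(R2)] The eigenvalues of $J_\Lambda$ are at least $N^{-20}$ apart.
\item[(R3)] The number of $j$ with $x_j\in\Lambda$ and $\la_j\in I$ is $O_*(1+|\Lambda||I|)$, and it equals $|\Lambda|\int_I\rho+O_*(N^{1/2})$.
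\item[(R4)] $q_m(0)=\ell m+O_*(N^{1/2})$ for all $m$.
\end{enumerate}
The appendix shows that $J$ is regular with probability $1-O(N^{-12})$. The pair $(J,S)$ is \textit{typical} if $J$ is regular and $S$ is stable. Atypical pairs contribute $O(N^{-5})$ to the expectations in Section \ref{s-main}, and will be ignored there.

We shall often use the following \textit{matching principle}. Suppose that two restrictions of regular matrices have the same sites and coefficients within distance $L+1$ of the center of an eigenvector of the first. By (R1), the truncation of this eigenvector is an approximate eigenvector of the second. By (R2), the second matrix has a unique eigenpair negligibly close to the given one, up to sign. The two centers are within $L$ of each other, and distinct eigenpairs have distinct matches. Also, by (R1) and orthogonality, an interval of length $O(L)$ contains $O(L)$ centers.

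The three-term recurrence gives, whenever $\psi_j(m)\ne0$,
\begin{equation}\label{wj}
\log w_j=\log\psi_j(m)^2-q_m(0)-2\sum_{\mu\in\spec J_{[1,m-1]}}\log|\la_j-\mu| .
\end{equation}
Formulas of this kind are central in \cite{A1}. For regular $J$ and $m=x_j$, every $\mu$ in \eqref{wj} satisfies
\begin{equation}\label{dirsep}
|\la_j-\mu|\ge N^{-22}.
\end{equation}
Otherwise $\mu\notin\spec J$ and $\sum_i\psi_i(m)^2/(\la_i-\mu)=0$. This is impossible, since the $j$th term exceeds $N^{21}$ in modulus and the others total at most $2N^{20}$.

Let $\log_*z=\log\max(|z|,N^{-30})$ and $U_S(z)=2\sum_{i\in S}\log_*(z-\la_i)$. With $S_m=\{i:x_i<m\}$, define the \textit{dressed phase}
\begin{equation}\label{hdef}
h_m(\la)=\zeta-q_m(0)-t\la+U_S(\la)-U_{S_m}(\la).
\end{equation}
Apart from $O(L)$ exceptions, the eigenvalues of $J_{[1,x_j-1]}$ match those labeled by $S_{x_j}$. Hence \eqref{yj}, \eqref{wj} and \eqref{dirsep} give
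\begin{equation}\label{yh}
y_j=h_m(\la_j)+O_*(1)\qquad\text{if }|m-x_j|\le100L .
\end{equation}

\subsection{A comparison principle}
The choice of $S$ is a discrete form of the Lax--Levermore problem \cite{LL,DM}. The next lemma shows that stability determines $U_S$ almost uniquely.

\begin{lemma}\label{l-comp}
Consider at most $2N$ points $\la_j\in[-\frac1{20},\frac1{20}]$ that are $N^{-20}$ apart, two sets of labels $S,S'$, and $R\ge1$. Put $U=U_S-U_{S'}$. Suppose that $U(\la_j)\ge-R$ for $j\in S\setminus S'$ and $U(\la_j)\le R$ for $j\in S'\setminus S$. Then $|U|\le CR\log N$ on $[-1,1]$.
\end{lemma}

\begin{proof}
The function $\log_*(z-\la_j)$ is the potential of the uniform probability measure on the circle $|z-\la_j|=N^{-30}$. On this circle, $|U-U(\la_j)|\le1$. By symmetry we may assume that $S\ne S'$ and $d=|S|-|S'|\ge0$. Then $U$ is superharmonic on the Riemann sphere away from the circles of $S\setminus S'$, so $U\ge-R-1$ everywhere. Its mean over $|z|=1/e$ is $-2d$, whence $d\le R$.

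Delete $d$ elements of $S\setminus S'$. This changes $U$ by at most $60d\log N$ on the unit disk. The new function is subharmonic on the sphere away from the circles of $S'\setminus S$, and the maximum principle gives the upper bound.
\end{proof}

\subsection{The zero of the phase}
Let $\varsigma_m=\sum_{i\in S}\delta_{\la_i}-\sum_{i\in S_m}\delta_{\la_i}$, so that the last two terms of \eqref{hdef} equal $2\int\log_*(\la-\mu)\,\varsigma_m(d\mu)$.

\begin{lemma}\label{l-phase}
Let $(J,S)$ be typical.

\textup{(a)} For all $m$ and $|\la|\le1$, we have $h_m(\la)=\Gamma(\la)(X(\la)-m)+O_*(N^{3/4})$. Moreover, $|S|=\int\rho X+O_*(N^{3/4})$.

\textup{(b)} For $m\in\cM$, each atom $\la_i$ of $\varsigma_m$ satisfies $|x_i-m|\le CN|\la_i-\la_m^*|+O_*(N^{3/4})$.

\textup{(c)} If $m\in\cM$ and $\la$, $\la+\delta$ are within $N^{-1/5}$ of $\la_m^*$, then
\begin{equation}\label{lin}
h_m(\la+\delta)-h_m(\la)=-\kappa_m\delta+O_*\big(1+N^{7/8}|\delta|\big).
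\end{equation}
The term $1$ can be omitted if $|\delta|\le\frac12N^{-7/8}$ and $\varsigma_m$ has no atom within $N^{-7/8}$ of $\la$. Both statements remain true if $O(L)$ atoms are deleted from $\varsigma_m$.
\end{lemma}

\begin{proof}
Let $S^0=\{j:x_j\le X(\la_j)\}$. Cut the spectral interval into pieces of length $N^{-1/4}$. By (R3), uniformly in $E$,
\[
\#\{j\in S^0:\la_j\le E\}=\int_{-\infty}^E\rho X+O_*(N^{3/4}).
\]
Since $\log_*$ has variation $O(\log N)$ on $[-2,2]$, integration by parts gives $U_{S^0}=T(\rho X)+O_*(N^{3/4})$. Likewise $U_{S_m}=mT\rho+O_*(N^{1/2})$. By (R4) and \eqref{Xeq}, the formula for $h_m$ in (a) holds with $S^0$ in place of $S$. Together with \eqref{yh} and the stability of $S$, this verifies the hypothesis of Lemma \ref{l-comp} for $S$ and $S^0$, with $R=O_*(N^{3/4})$. The formula for $h_m$ follows.

Using stability again, $j\in S\triangle S^0$ implies $x_j=X(\la_j)+O_*(N^{3/4})$. This proves (b). By (R3) it also gives $|S\triangle S^0|=O_*(N^{3/4})$, which completes (a). In addition, the distribution functions of $\varsigma_m$ and $\rho(X-m)\,d\mu$ differ by $O_*(N^{3/4})$.

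For (c), split $\varsigma_m$ at distance $N^{-1/8}$ from $\la_m^*$. The far part, together with the term $-t\la$, has derivative
\[
-t+2\int\frac{\rho(\mu)(X(\mu)-m)}{\la_m^*-\mu}\,d\mu+O_*(N^{7/8})=-\kappa_m+O_*(N^{7/8}).
\]
Here we integrated by parts, and used $X(\mu)-m=-t(v(\mu)-v(\la_m^*))$ and the formula for $\Gamma v'$ from the proof of Lemma \ref{l-v}.

By (b) and (R3), the near part has $O_*(1+N^{7/8}|I|)$ atoms in any interval $I$. Each atom within $2|\delta|$ of $\la$ contributes $O(\log N)$ to the increment. The atoms at distance between $d$ and $2d$, where $d\ge2|\delta|$, contribute $O_*\big((1+N^{7/8}d)|\delta|/d\big)$ in total. Summation over dyadic $d$ proves all the assertions in (c).
\end{proof}

By \eqref{yh} and Lemma \ref{l-phase}(a), if $j$ is active and $|m-x_j|\le100L$, then
\begin{equation}\label{ray}
m\in\cM,\qquad \la_j=\la_m^*+O_*(N^{-1/4}).
\end{equation}

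\section{Relaxation: Proof of Theorem \ref{main}}\label{s-main}

\subsection{The density of active poles}\label{ss-dens}
Fix $m\in\cM$ and a radius $R\in\{5L,50L\}$. Let $J^m=J_{[m-R,m+R]}$, and let $\mu_m$ be its spectral measure at $m$. The appendix shows that the density of $\E\mu_m$ differs negligibly from $\rho$, uniformly in $\la$.

Let $\hat J$ be obtained from $J$ by replacing the entries of $J^m$ with independent copies. Draw $\hat S$ for $\hat J$ using fresh randomness. Then $(\hat J,\hat S)$ has the law of $(J,S)$ and is \textit{independent of} $J^m$. Hats refer to this pair.

Suppose that both pairs are typical. All but $O(L)$ of their eigenvalues match, so $q_{m'}(0)$ and $U_{S_{m'}}$ change by $O_*(1)$, for every $m'$. Identify the matched eigenvalues and discard the others. By \eqref{yh} and stability, Lemma \ref{l-comp} applies to $S$ and $\hat S$, its parameter being $O_*(1)$. Therefore
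\begin{equation}\label{cavity}
h_{m'}=\hat h_{m'}+O_*(1)\ \text{ for all }m',\qquad y_j=\hat y_j+O_*(1)\ \text{ for matched }j .
\end{equation}

Let $Y\subset[-20K,20K]$ be an interval. By \eqref{yh}, \eqref{cavity} and Lemma \ref{l-phase}, there is an interval $\hat I_m(Y)$, determined by the hatted pair, such that
\begin{equation}\label{window}
|\hat I_m(Y)|=O_*\Big(\frac{1+|Y|}N\Big),\qquad
y_j\in Y,\ |x_j-m|\le L\ \Longrightarrow\ \la_j\in\hat I_m(Y).
\end{equation}
We enlarge it by $1/N$, so that it also contains the matching eigenvalue of $J^m$. Define
\[
\cN(Y)=\#\{j:y_j\in Y\},\qquad
\pi^\sigma=\frac1K\sum_{j:\,\sigma_j=\sigma}\varphi(-s_j/K)\,\delta_{\la_j}.
\]

\begin{proposition}\label{p-dens}
\textup{(a)} For intervals $Y\subset[-15K,15K]$, we have $\E\,\cN(Y)^2=O_*\big((1+|Y|)^2\big)$.

\textup{(b)} The quantity $\varepsilon_N=\max_\sigma\sup_E\big|\pi^\sigma(-\infty,E]-\int_{-\infty}^E\n\big|$ satisfies $\E\,\varepsilon_N^2=O_*(K^{-1/5})$.
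\end{proposition}

\begin{proof}
Insert $1=\sum_m\psi_j(m)^2$ and use the matching principle. Up to a negligible error, $\cN(Y)\le\sum_{m\in\cM}\mu_m(\hat I_m(Y))$. Given the hatted pair, the $m$th term has mean $O_*((1+|Y|)/N)$. Hence $\E\,\cN(Y)=O_*(1+|Y|)$. By \eqref{cavity}, we also have $\cN(Y)\le\hat\cN(Y^+)+O(L)$, where $Y^+$ is an $O_*(1)$-neighborhood of $Y$. Multiplying the $m$th term by this bound and using independence proves (a).

For (b), let $g$ be $1$-Lipschitz with $|g|\le1$, and put $G=\int g\,d\pi^\sigma$. For stable $S$ we have $G=\sum_mG_m$, where
\[
G_m=\frac1K\sum_j\psi_j(m)^2g(\la_j)\,\varphi(-\sigma y_j/K).
\]
The terms with $m\notin\cM$ are negligible. For $m\in\cM$, with $Y=[-3K,3K]$, relations \eqref{yh} and \eqref{cavity} give, up to negligible errors,
\begin{align*}
G_m&=\frac1K\int g(\la)\,\varphi\big(-\sigma\hat h_m(\la)/K\big)\,\mu_m(d\la)+O_*(K^{-2})\,\mu_m(\hat I_m(Y)),\\
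G&=\hat G+O_*\big(K^{-1}+K^{-2}\hat\cN(Y)\big).
\end{align*}
By Lemma \ref{l-phase}, the continuous function $\hat h_m$ has a zero $\la_0=\la_m^*+O_*(N^{-1/4})$. The integrand vanishes unless $\la-\la_0=O_*(K/N)$, and in that range $\hat h_m(\la)=-\kappa_m(\la-\la_0)+O_*(1)$. The H\"older continuity of $\rho$ therefore gives
\[
\E(G_m\mid\hat J,\hat S)=\frac{(g\rho)(\la_m^*)}{\kappa_m}+O_*\Big(\frac1{NK}\Big).
\]
Consecutive points $\la_m^*$ are separated by $(1+O(N^{-1/2}))/(tv'(\la_m^*))$. So the main terms form a Riemann sum for $\int g\rho/\Gamma=\int g\n$. We conclude that
\[
\E G=\int g\n+O_*(K^{-1}),\qquad \E G^2=\sum_m\E(G_mG)=\Big(\int g\n\Big)^2+O_*(K^{-1}).
\]
Apply this, after normalization, to ramp functions of width $K^{-1/10}$ placed on a grid of the same mesh. Summing the $O(K^{1/10})$ mean square errors gives $\E\,\varepsilon_N^2=O_*(K^{-1/5}+K^{-7/10})$.
\end{proof}

\begin{lemma}\label{l-good}
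With probability $1-O_*(K^{-1})$, the pair $(J,S)$ is typical and has the following properties.
\begin{enumerate}
\item[(G1)] There are at most $K^2$ active poles, and $\cN([-2L,2L])\le K^{1/2}$.
\item[(G2)] If $j$ is active and $20L\le|x_i-x_j|\le N^{4/5}$, then $|\la_i-\la_j|>N^{-7/8}$.
\item[(G3)] If $i,j$ are active, $|x_i-x_j|\ge20L$ and $|x_k-x_j|\le5L$, then $|\la_i-\la_k|>\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Property (G1) follows from Proposition \ref{p-dens}(a). For the other two, sum over the possible values $m$ of $x_i$, and resample at $m$ with radius $5L$. The poles $j$ and $k$ then have matches in $\hat J$.

A violation of (G2) requires an eigenvalue of $J^m$ within $2N^{-7/8}$ of some $\hat\la_j$ with $|\hat y_j|\le11K$ and $|\hat x_j-m|\le2N^{4/5}$. By independence, \eqref{wegner} and equality of laws, the sum over $m$ of these probabilities is $O_*(KN^{4/5-7/8})$.

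Let $\mathcal E$ be the set of eigenvalues centered within $7L$ of the center of a pole with $|y|\le11K$. Then $\E|\mathcal E|=O_*(K)$. By \eqref{ray}, a violation of (G3) requires both $\dist(\la_m^*,\hat{\mathcal E})\le2\eta$ and an eigenvalue of $J^m$ in $\hat I_m([-10K,10K])$. The total probability is at most
\[
O_*(K/N)\sum_{m\in\cM}\Prob\big(\dist(\la_m^*,\mathcal E)\le2\eta\big)=O_*(K^2\eta).
\]
Both bounds are $O_*(K^{-1})$.
\end{proof}

\subsection{Moving one pole}
We use test functions of the two forms
\begin{equation}\label{tests}
\Psi(p,\om)=\chi(p)\exp\Big(-\sum_{p'\in\om}g(p')\Big),\qquad
\Psi(p,\om)=\chi(p)\min\big(1,\epsilon\,\Upsilon(p,\om)\big).
\end{equation}
Here $0\le\chi\le1$ has Lipschitz constant $O(1)$ and vanishes for $|s|>L$. The number $\epsilon>0$ and the compactly supported Lipschitz function $g\ge0$ do not depend on $N$. Write $p+r=(\la,s+r,\sigma)$, and define
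\begin{equation}\label{Ir}
I(r)=\E\sum_j\Psi(p_j+r,\om_j)\,\frac{D(\om)}{D(\om_j\cup\{p_j+r\})}.
\end{equation}
For $r\ge0$ the ratio is at most one.

\begin{proposition}\label{p-move}
Uniformly for $r,r'\in[0,2K]$, we have $I(r)=I(r')+O_*(K^{-1/2})$.
\end{proposition}

\begin{proof}
By symmetry it suffices to bound $I(r)$ from above. By \eqref{recon},
\begin{equation}\label{Ir2}
I(r)=\E_J\sum_S\sum_j\sum_m\psi_j(m)^2\,\frac{\Psi(p_j+r,\om_j)}{D(\om_j\cup\{p_j+r\})}.
\end{equation}
The contributing poles $j$ are active, and their number has second moment $O_*(1)$. By the Cauchy--Schwarz inequality, we may keep only the pairs $(J,S)$ of Lemma \ref{l-good}, at a cost $O_*(K^{-1/2})$. We may also assume that $|m-x_j|\le L$.

Take $R=50L$. Let $(\la,\psi)$ be the eigenpair of $J^m$ that matches $j$, and replace $\psi_j(m)^2$ by $\psi(m)^2$. Let $J^{m,0}$ be $J^m$ with the site $m$ deleted. We keep only the terms with
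\begin{equation}\label{movable}
\dist(\la,\spec J^{m,0})\ge\eta,\qquad f(b_m)\ge\eta .
\end{equation}
By \eqref{avg}, \eqref{wegner} and \eqref{window}, the discarded terms total $O_*(K\eta)$. By interlacing and matching, \eqref{movable} implies
\begin{equation}\label{isolated}
|\la_k-\la_j|\ge\eta/2\qquad\text{if }k\ne j\text{ and }|x_k-m|\le40L .
\end{equation}
In view of \eqref{ray}, all such $k$ are inactive.

\smallskip
\noindent\textit{The change of variables.} Let $B_m$ refer to $J^m$. Put $\delta=-\sigma_j(r-r')/\kappa_m$, and let $J'$ be obtained from $J$ by replacing $b_m=B_m(\la)$ with $b_m'=B_m(\la+\delta)$. By \eqref{movable},
\begin{equation}\label{beta}
|b_m'-b_m|\le\beta:=\frac{CK}{N\eta^2},\qquad
\frac{f(b_m')}{f(b_m)}=1+O(\beta/\eta),\qquad
\frac{B_m'(\la+\delta)}{B_m'(\la)}=1+O(\beta).
\end{equation}
For fixed $m$ and $\sigma_j$, this is a translation of the integration variable in \eqref{avg}. Since $\sum_S1/D(\om)=1$, the terms for which $J'$ is not regular total $O(N\cdot N^{-12})$. We discard them too.

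The eigenpairs of $J$ centered more than $L+1$ from $m$ match eigenpairs of $J'$. The remaining $O(L)$ eigenvectors of $J$ and of $J'$ span negligibly close subspaces. By the min--max principle, their eigenvalues, paired in increasing order, differ by at most $2\beta$. This gives a bijection between the two spectra, and we use it to carry $S$ to a set $S'$. Primes refer to $(J',S')$. The same pairing is available for $J_{[1,x]}$ and $J'_{[1,x]}$ when $x\ge m+10L$. By \eqref{beta} and \eqref{isolated}, $\la_j'=\la_j+\delta$ up to a negligible error.

\smallskip
\noindent\textit{The other active poles.} Let $i\ne j$ be active, so that $|x_i-m|>40L$. Use \eqref{yj}, and \eqref{wj} at the site $x_i$. The quantities $\la_i$ and $\psi_i(x_i)^2$ change negligibly, and $q_{x_i}(0)$ does not change. By (R2) and \eqref{dirsep}, eigenvalues that move negligibly have a negligible effect. The other $O(L)$ eigenvalues move by at most $2\beta$, and by (G3) they lie at least $\eta/2$ from $\la_i$. Thus
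\begin{equation}\label{others}
s_i'=s_i+O_*(\beta/\eta).
\end{equation}

\smallskip
\noindent\textit{The moving pole.} Use \eqref{wj} at the site $m$, noting that $J_{[1,m-1]}$ is unchanged. Let $\varsigma^\circ$ be the part of $\varsigma_m$ coming from poles centered more than $3L$ from $m$. Cancelling matched eigenvalues, we find, up to a negligible error,
\[
y_j=\zeta-q_m(0)-t\la_j+\log\psi_j(m)^2+2\int\log|\la_j-\mu|\,\varsigma^\circ(d\mu)+2\sum\pm\log|\la_j-\mu| .
\]
The last sum has $O(L)$ terms. Its points $\mu$ are eigenvalues of $J$ or $J_{[1,m-1]}$ centered within $3L$ of $m$, and they lie at least $\eta/2$ from $\la_j$ by \eqref{movable} and \eqref{isolated}. The same formula holds for $y_j'$, with $\la_j'$ and $\psi_j'$, the same $\varsigma^\circ$, and these $\mu$ moved by at most $2\beta$.

By Lemma \ref{l-phase}(b), (G2) and \eqref{isolated}, $\varsigma^\circ$ has no atom within $N^{-7/8}$ of $\la_j$. The sharper form of \eqref{lin}, together with \eqref{beta}, gives
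\begin{equation}\label{self}
s_j'+r'=s_j+r+O_*(KN^{-1/8}).
\end{equation}

\smallskip
\noindent\textit{The inactive poles.} These have $s_k<-10K$. Each $h_{m'}$ changes by $O_*(1)$, because only $O(L)$ eigenvalues move appreciably. So $s_k'<-9K$ if $\la_k$ moves negligibly. Otherwise $k$ is centered near $m$. Then \eqref{isolated}, \eqref{yh} and Lemma \ref{l-phase}(a) show that $y_k$ and $y_k'$ have the same sign and modulus at least $cN\eta$. Again $s_k'<-9K$.

\smallskip
\noindent\textit{Comparison of the terms.} Consider $D(\om_j\cup\{p_j+r\})$ and $D(\om_j'\cup\{p_j'+r'\})$, both of which are at least one. By Lemma \ref{l-det}(a) and (G1), the summands containing an inactive pole total at most $\exp(-9K+O_*(K^{1/2}))$. By (G1), (G3), \eqref{others} and \eqref{self}, the logarithms of the remaining corresponding summands differ by
\[
O_*\big(K^2\beta/\eta+KN^{-1/8}\big)=O(K^{-1}).
\]
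Hence the two denominators have ratio $1+O(K^{-1})$. The same estimates give $\Psi(p_j+r,\om_j)=\Psi(p_j'+r',\om_j')+O(K^{-1})$ for both forms in \eqref{tests}. This additive error contributes $O_*(K^{-1})$ to \eqref{Ir2}.

Finally, the map $(\la,S)\mapsto(\la+\delta,S')$ is injective and preserves Lebesgue measure times counting measure. By \eqref{avg} and \eqref{beta}, the retained terms total at most $(1+O(K^{-1}))I(r')+O_*(K^{-1})$. Since $I(r')=O_*(1)$, the proof is complete.
\end{proof}

\subsection{The limit of the pole configuration}

\begin{proposition}\label{p-limit}
We have $0<Z<\infty$. As $N\to\infty$, the variables $\Xi(\om)$ are tight, and the law of $\om$ converges to $Z^{-1}D^{-1}\cL$.
\end{proposition}

\begin{proof}
We use only Propositions \ref{p-dens} and \ref{p-move}, the identity \eqref{flip}, and the fact that with probability $1-O(N^{-12})$ there are at most $2N$ eigenvalues, which are $N^{-20}$ apart.

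Average $I(0)=I(r)+o(1)$ against $K^{-1}\varphi(r/K)\,dr$, and substitute $s=s_j+r$. Since $|s|\le L$, replacing $\varphi((s-s_j)/K)$ by $\varphi(-s_j/K)$ costs $O_*(K^{-1})$. With $p=(\la_j,s,\sigma_j)$ on the right, we obtain
\begin{equation}\label{basic}
\E\sum_j\Psi(p_j,\om_j)=\E\sum_j\frac{\varphi(-s_j/K)}K\int\Psi(p,\om_j)\,\frac{D(\om)}{D(\om_j\cup p)}\,ds+o(1).
\end{equation}
The ratio is at most one wherever the rest of the integrand is nonzero.

\smallskip
\noindent\textit{Tightness.} Take $\Psi=e^{-|s|/8}$, cut off near $|s|=L$. Then \eqref{basic} gives $\E\sum_je^{-|s_j|/8}\le C$. By \eqref{flip},
\begin{equation}\label{one}
\E\sum_je^{s_j/8}\le C .
\end{equation}
Next fix $M$. Take the second form in \eqref{tests}, with $\chi=1$ for $-L+1\le s\le M$ and $\chi=0$ for $s\ge M+1$. Pairs in which one pole has $s<-L+1$ contribute negligibly to $\Upsilon$. For each other pole $p_i$, the function $\la\mapsto\min(1,\epsilon e^{(s+s_i)/8}|\la-\la_i|^{-1/2})$ has variation at most $2$. Its integral against $\pi^\sigma$ is therefore at most $C\epsilon e^{(s+s_i)/8}+C\varepsilon_N$. Sum over $i$, integrate in $s$, and use \eqref{one} and Proposition \ref{p-dens}. This gives
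\[
\E\sum_{j:\,s_j\le M}\min\big(1,\epsilon\,\Upsilon(p_j,\om_j)\big)\le C_M\epsilon+o(1).
\]
Together with \eqref{one}, this proves that $\Xi(\om)$ is tight. The same estimate shows that $\Xi(\om_j\cup p)$ is tight under the measure $\E\sum_jK^{-1}\varphi(-s_j/K)\int_{|s|\le M}ds$.

\smallskip
\noindent\textit{The insertion identity.} By Lemma \ref{l-det}(b), the law of $\om$ has limit points. Let $\Q$ be one of them; then $\Xi<\infty$ almost surely under $\Q$. Take the first form in \eqref{tests}, with $\chi$ fixed and compactly supported and $g\ge\epsilon\chi$. The sum on the left of \eqref{basic} is then a bounded continuous function of $\om$.

On the right, $s_j\le-K$ tends to $-\infty$. By Proposition \ref{p-dens}(b), the distribution of $(\om,\om_j\cup p,p)$ converges to that of $(\om,\om\cup p,p)$ under $\Q\otimes\mathfrak m$. The ratio of the $D$'s passes to the limit by the tightness just proved and Lemma \ref{l-det}(b). Hence
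\begin{equation}\label{gnz}
\int\sum_{p\in\om}\Psi(p,\om\setminus p)\,\Q(d\om)=\iint\Psi(p,\om)\,\frac{D(\om)}{D(\om\cup p)}\,\mathfrak m(dp)\,\Q(d\om).
\end{equation}
Monotone convergence removes the restriction $g\ge\epsilon\chi$. Since Laplace functionals determine measures, \eqref{gnz} holds for every measurable $\Psi\ge0$. It is an equation of Georgii--Nguyen--Zessin type \cite{NZ}.

\smallskip
\noindent\textit{Uniqueness.} Write $\om^>$ and $\om^\le$ for the parts of $\om$ with $s>-M$ and $s\le-M$. The first part is almost surely finite. Iterating \eqref{gnz} gives
\[
\int F\,\mathbf 1_{|\om^>|=k}\,d\Q=\frac1{k!}\iint F(\om\cup\mathbf p)\,\frac{D(\om)\,\mathbf 1_{\om^>=\emptyset}}{D(\om\cup\mathbf p)}\,\mathfrak m^{\otimes k}(d\mathbf p)\,\Q(d\om),
\]
where the $k$ poles $\mathbf p$ range over $\{s>-M\}$. On this region, $\sum_k\mathfrak m^{\otimes k}/k!$ is a constant multiple of the marginal of $\cL$.

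Let $F$ be bounded, depend only on the poles with $s>-M_0$, and vanish if some pole has $s>M_0$. For $M\ge M_0$ we obtain
\begin{equation}\label{dlr}
\E_\Q(F\mid\om^\le)=c_M(\om)\int\frac{F(\xi)}{D(\xi^>\cup\om^\le)}\,\cL(d\xi),
\end{equation}
with $c_M$ independent of $F$. If $\Xi(\om)<\infty$, then $\Xi(\xi\cup\om)$ has finite mean under every Poisson law $\Pi_{M_0}$, so it is finite for $\cL$-almost every $\xi$. By Lemma \ref{l-det}(b), $D(\xi^>\cup\om^\le)\to D(\xi)$ as $M\to\infty$. Since $D\ge1$ and $F$ is supported on a set of finite $\cL$-measure, the integral in \eqref{dlr} tends to $\int FD^{-1}d\cL$.

The left side of \eqref{dlr} converges almost surely by the reverse martingale theorem. One choice of $F$ with positive integral shows that $c_M$ converges almost surely to a bounded limit $c$. Taking expectations gives $\int F\,d\Q=(\E_\Q c)\int FD^{-1}d\cL$ for all such $F$. So $\Q$ is a multiple of $D^{-1}\cL$. As $\Q$ is a probability measure, $0<Z<\infty$ and $\Q=Z^{-1}D^{-1}\cL$.
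\end{proof}

\subsection{Reconstruction of the lattice}\label{ss-rec}
Let $F$ be a bounded continuous function of finitely many coefficients. By \eqref{recon},
\begin{equation}\label{palm}
\sum_n\varphi\big(q_n(t)-\zeta\big)F\big(\vartheta^nJ(t)\big)=\sum_k\varphi\big(Q_k(\om,0)\big)F\big(\vartheta^kJ(\om)\big),
\end{equation}
where terms involving sites outside the chain are omitted. By \eqref{norm}, at most one term is nonzero.

Under $\Q$ there are infinitely many poles of each sign, so every $D_k$ is positive. By Lemma \ref{l-det}(b) and Proposition \ref{p-limit}, the variables $Q_k(\om,0)$ and $\partial_uQ_k(\om,0)$ converge jointly in law. Since $Q_{k+1}-Q_k>5$, the index of the nonzero term is tight. Hence the expectation of \eqref{palm} tends to $\ell^{-1}\int F\,d\nu$, with $\nu$ defined by \eqref{nu}. The convergence is uniform in $\zeta$.

By \eqref{moser}, $\Prob(|S|=n\mid J)$ is proportional to $\exp\sum_{k\le n}(\zeta-q_k(t))$. In view of \eqref{norm}, $|S|$ differs from $\#\{n:q_n(t)<\zeta\}$ by a tight amount. By Lemma \ref{l-phase}(a), this number is $\zeta/\ell-t\int\rho v+o(N)$ in probability. Integrating \eqref{palm} over $\zeta\in[\ell N/3,2\ell N/3]$ therefore gives
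\[
\frac3N\sum_{n\in\mathcal I}\E F\big(\vartheta^nJ(t)\big)\longrightarrow\int F\,d\nu,\qquad
\mathcal I=\Big[\frac N3,\frac{2N}3\Big]-t\int\rho v\ \subset\ \Big[\frac N4,\frac{3N}4\Big].
\]
On $\mathcal I$ the open chain may be replaced by the infinite lattice, for which all the summands are equal. The choice $F=1$ shows that $\nu$ is a probability measure. This proves Theorem \ref{main}.\qed

\section{The Gibbs Ensemble: Proof of Theorem \ref{gge}}\label{s-gge}

\noindent\textbf{The half-line limit.} We use the change of variables of Dumitriu and Edelman \cite{DE}. Under \eqref{gibbs}, the eigenvalues have density proportional to $\prod_{i<j}|\la_i-\la_j|^{2P/M}\prod_je^{-V(\la_j)}$. The weights $\psi_j(1)^2$ are independent of them, and are distributed as normalized independent gamma variables $w_j$ of shape $P/M$.

By \cite{GZ}, the empirical measure of the eigenvalues satisfies a large deviation principle whose rate function is, up to a constant,
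\[
\int(V+\log\mu)\,d\mu-P\iint\log|\la-\la'|\,\mu(d\la)\,\mu(d\la') .
\]
By \eqref{TBA}, this is a constant plus the relative entropy of $\mu$ with respect to $\n/P$, plus $P$ times the logarithmic energy of $\mu-\n/P$. So the empirical measure converges to $\n/P$. For continuous $g\ge0$,
\[
\E\,e^{-\sum w_jg(\la_j)}=\E\prod_j\big(1+g(\la_j)\big)^{-P/M}\longrightarrow\exp\Big(-\int\log(1+g)\,\n\,d\la\Big).
\]
Hence $\sum w_j\delta_{\la_j}$ converges in law to the measure of the same form in which $(\la_j,w_j)$ is a Poisson process with intensity
\begin{equation}\label{poisson}
\n(\la)\,d\la\;e^{-w}\,d\log w .
\end{equation}
Jacobi coefficients are continuous functions of the moments of an infinitely supported measure. Thus $\mathbb G$ exists, and it is the law of the Jacobi matrix of this random measure.

\medskip
\noindent\textbf{Truncation.} Put $x_j=-\log w_j/\Gamma(\la_j)$. The points $(\la_j,x_j)$ have intensity $\rho(\la)e^{-w}d\la\,dx$. With probability $1-O(N^{-12})$, those with $x_j\le N$ number at most $2N$, have $N^{-20}$-separated eigenvalues, and satisfy the counting estimates (R3). Let $\mu'$ be the part of $\sum w_j\delta_{\la_j}$ that they carry, and let $\mu''$ be the rest.

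For $A=\{i:x_i\le4N/5\}$ we have $U_A=\frac45N(\Gamma-\ell)+O_*(N^{1/2})$. Let $g$ be a real polynomial of degree at most $3N/4$. Lagrange interpolation at the nodes $A$ and the Cauchy--Schwarz inequality give
\[
g(\la)^2\le\sum_{i\in A}\frac{e^{U_A(\la)-U_A(\la_i)}}{w_i}\int g^2d\mu'\le e^{\frac45N\Gamma(\la)+o(N)}\int g^2d\mu' .
\]
The sum $\sum_{x_j>N}w_je^{\frac45N\Gamma(\la_j)}$ has exponentially small mean. So $\int g^2d\mu''\le e^{-cN}\int g^2d\mu'$ for all such $g$, with probability tending to one.

The ratio $e^{-q_n(u)}$ in \eqref{moser} is the least value of $\sum_jw_je^{-u\la_j}g(\la_j)^2$ over monic $g$ of degree $n-1$. Dropping $\mu''$ therefore changes $q_n(u)$ by $O(e^{-cN})$ for $n\le3N/4$ and $|u|\le1$. Since $\ddot q_n$ is bounded, the velocities change by $o(1)$. It suffices to treat the finite chain with spectral data $\mu'$.

\medskip
\noindent\textbf{The pole configuration.} Define $S$ and $\om$ for this chain as in Section \ref{s-rep}, with $t=0$. Lemma \ref{l-comp}, applied to $S$ and $\{j:x_j\le\zeta/\ell\}$, gives
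\[
y_j=\Gamma(\la_j)(\zeta/\ell-x_j)+O_*(N^{1/2}),\qquad |S|=\zeta/\ell+O_*(N^{1/2}).
\]
Thus poles with $|y_j|\le20K$ have $x_j\in[N/4,3N/4]$, where the factor $e^{-w}$ in \eqref{poisson} differs negligibly from one.

We use Mecke's formula: the mean of a sum over the points of a Poisson process equals the integral, against the intensity, of the mean with one point added. Changing $\log w_j$ at fixed $S$ changes only $s_j$. So Proposition \ref{p-move} follows from the translation invariance of $d\log w$.

For Proposition \ref{p-dens}, let hats refer to the process without the added point $(\la,w)$. By Lemma \ref{l-comp}, adding the point changes $U_S$ and all the other $y_j$ by $O_*(1)$. The added point has $y=\log w+\zeta+U_{\hat S}(\la)+O_*(1)$. Integrating in $\log w$, we obtain for every typical hatted configuration
\[
\iint\mathbf 1_{y\in Y}\,\n\,d\la\,d\log w=O_*(1+|Y|),\qquad
\frac1K\iint g\,\varphi(-\sigma y/K)\,\n\,d\la\,d\log w=\int g\n+O_*(K^{-1}).
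\]
These replace the conditional expectations in the proof of Proposition \ref{p-dens}, and the first and second moment computations there are otherwise unchanged.

Consequently Proposition \ref{p-limit} holds for this chain. Section \ref{ss-rec}, with $t=0$, shows that the average of $\vartheta^k\mathbb G$ over $k\in[N/3,2N/3]$ converges to $\nu$. Replacing $N$ by $3N$ proves Theorem \ref{gge}.\qed

\section{Conclusions}\label{s-concl}

For the initial states (A), the infinite Toda lattice relaxes to the generalized Gibbs ensemble selected by its conserved densities, and formula \eqref{nu} gives all local statistics of the limit. The argument uses localization of the Lax matrix only at time zero, which is why it applies away from equilibrium.

We have not obtained a rate of convergence. Unbounded data, and velocity laws without a density, are also not covered. A further question is whether the same method gives local equilibrium for slowly varying initial laws, where \eqref{Xeq} would be replaced by the hydrodynamic equations of \cite{Do,S2}.

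\appendix
\section{Appendix: The Initial Lax Matrix}

The facts below are standard for the Anderson model. We include proofs in order to cover random off-diagonal entries.

\medskip
\noindent\textbf{Localization.} For every finite interval $\Lambda$ and $x,y\in\Lambda$,
\begin{equation}\label{ks}
\E\sum_\psi|\psi(x)\psi(y)|\le Ce^{-c|x-y|},
\end{equation}
where $\psi$ runs over the normalized eigenvectors of $J_\Lambda$. We follow Kunz and Souillard \cite{KS}.

Let $x<y$. Condition on all the $a_k$ and on the $b_k$ with $k\notin[x,y]$. We have $\psi(k)/\psi(k-1)=a_{k-1}/d_k$, where $d_k=\la-b_k-a_k^2/d_{k+1}$ is computed from the right end of $\Lambda$. On $L^2(\R)$, define
\[
\mathcal U_ag(u)=\frac a{|u|}\,g\Big(\frac{a^2}u\Big),\qquad \mathcal Cg(d)=\int f(\la-d-u)\,g(u)\,du .
\]
The first operator is unitary and the second is a contraction. Apply \eqref{avg} at $x$, and integrate successively over $b_y,\dots,b_{x+1}$. The left side of \eqref{ks} is then at most
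\[
\|f\|_2^2\int_{-1}^1\big\|\mathcal C\,\mathcal U_{a_{x+1}}\cdots\mathcal C\,\mathcal U_{a_{y-1}}\big\|\,d\la .
\]
It suffices to show that $\|\mathcal C\,\mathcal U_a\mathcal C\|$ stays away from $1$ for $0<a\le1$ and $|\la|\le1$.

Suppose that $\|g_n\|\le1$ and $\|\mathcal Cg_n\|\to1$. The Fourier transform of $f$ has modulus less than one away from the origin, so the transforms of $g_n$ and $\mathcal Cg_n$ concentrate at the origin. Both sequences therefore tend to zero in $L^2[-1,1]$. If $\|\mathcal C\,\mathcal U_{a}\mathcal Cg_n\|\to1$, with $a$ and $\la$ depending on $n$, it follows that $\mathcal Cg_n$ and $\mathcal U_a\mathcal Cg_n$ tend to zero in $L^2[-1,1]$. The second statement says that $\mathcal Cg_n$ tends to zero in $L^2(|u|\ge a^2)$. So $\|\mathcal Cg_n\|\to0$, a contradiction.

\medskip
\noindent\textbf{Regularity.} Property (R1) follows from \eqref{ks}, Markov's inequality and a union bound, since an eigenvector has modulus at least $N^{-1/2}$ at its center. By \eqref{wegner}, property (R2) fails with probability $O(N^{-16})$. Property (R4) is Hoeffding's inequality.

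For the first part of (R3), cover $[1,N]$ by the boxes $[kL,(k+5)L]\cap[1,N]$. Every eigenvalue of $J$ matches an eigenvalue of a box containing its center. Each box has $O(L)$ eigenvalues, and has one in a given interval $I$ with probability $O(L|I|)$. The boxes split into six independent families. Chernoff's inequality and a union bound over intervals with endpoints in $N^{-2}\Z$ give the claim.

For the second part, changing one coefficient or cutting one bond changes the eigenvalue counting function by at most one. So the mean counting function of $J_\Lambda$ is within $O(1)$ of $|\Lambda|\int^E\rho$. McDiarmid's inequality bounds the fluctuations by $O_*(N^{1/2})$, simultaneously for all $\Lambda$ and $E$. By matching, the eigenvalues of $J_\Lambda$ and those of $J$ centered in $\Lambda$ agree up to negligible errors, apart from $O(L)$ exceptions.

\medskip
\noindent\textbf{The density of states.} By \eqref{avg}, the averaged spectral measure of $J_{[-R,R]}$ at $0$ has density $\rho_R(\la)=\E f(B_0(\la))$. Each entry of a resolvent is bounded by the corresponding sum in \eqref{ks} divided by the distance to the spectrum. So \eqref{ks} and \eqref{wegner} give, for fixed real $\la$,
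\begin{equation}\label{green}
\big|(\la-J_{[1,R]})^{-1}(1,R)\big|\le e^{-cR}\quad\text{with probability }1-O(e^{-cR}).
\end{equation}
Since $f$ is bounded and Lipschitz, the resolvent identity gives $|\rho_{R+1}-\rho_R|\le Ce^{-cR}$. Hence $|\rho_R-\rho|\le Ce^{-cR}$.

Let $d=|\la-\la'|^{1/3}$ be small. Outside an event of probability $O(Rd)$, the poles of $B_0$ are at least $d$ away from $\la$ and $\la'$, and then $|B_0(\la)-B_0(\la')|\le Cd$. Thus $|\rho_R(\la)-\rho_R(\la')|\le CRd$. Taking $R$ to be a large multiple of $\log(1/d)$ shows that $\rho$ is $\frac14$-H\"older.

Finally, the left side of \eqref{green} equals $a_1\cdots a_{R-1}/|\det(\la-J_{[1,R]})|$. The logarithm is upper semicontinuous, so almost surely $\limsup R^{-1}\log|\det(\la-J_{[1,R]})|\le\frac12T\rho(\la)$. It follows that $\Gamma(\la)\ge2c>0$.

\end{document}
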